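\documentclass{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage{array}
\usepackage{enumitem}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\E}{\mathop{\mathbb{E}}}
\newcommand{\Prob}{\mathop{\mathbb{P}}}
\newcommand{\mc}{\mathcal}
\newcommand{\Ub}{\overline{U}}

\title{The Round--Bandwidth Tradeoff for MIS in the\\ Broadcast Congested Clique Is $n^{\Theta(1/r)}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We determine the tradeoff between rounds and message length for maximal independent set (MIS) in the broadcast congested clique, also known as adaptive distributed sketching. With $B$-bit messages and $\log^{1+\varepsilon}n\le B\le n$, the randomized round complexity is $\Theta(\log n/\log B)$. Thus $r$ rounds require messages of $n^{\Omega(1/r)}$ bits, polylogarithmic messages require $\Omega(\log n/\log\log n)$ rounds, and both bounds are attained. This answers a question of Assadi, Kol, and Zhang, whose bounds were $\Omega(n^{1/20^{r+1}})$ bits and $\Omega(\log\log n)$ rounds. For one round we obtain the exact order, $\Theta(n)$ bits, improving the $\Omega(n^{1/2-\varepsilon})$ bound of Assadi, Kol, and Oshman.

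The multi-round lower bound holds on a sparse Erd\H{o}s--R\'enyi graph $G(n,q)$, and it rules out even exponentially small success probability. For $B\ge\log n$, we show that $r$ rounds can only find independent sets with $O(q^{-1}r\log B)$ vertices, while every MIS has $\Omega(q^{-1}\log n)$ vertices. The same estimate shows that such protocols need $\Omega(\Delta/(r\log B))$ colors to color triangle-free graphs.

The proof adapts the shortlist round elimination that Khoury and Schild recently developed for the LOCAL model. Their argument needs two conditionally independent views, which a blackboard seems to rule out. We create such views by cutting the vertex set at random, and we use concentration of measure to keep the two sides of the cut equally well informed.
\end{abstract}

\tableofcontents

\section{Introduction}
\label{sec:intro}

In the broadcast congested clique, the vertices $V=[n]$ of an undirected graph $G$ act as players. Each player knows $n$, its own name, and the names of its neighbors. In each of $r$ rounds, all players simultaneously write a message of $B$ bits on a blackboard, which everybody reads before the next round. A referee who sees only the blackboard then announces the output.\footnote{If each player only has to learn its own membership in the output, one more round lets the referee learn the whole set. Messages of \emph{at most} $B$ bits can be padded to exactly $B+1$ bits.} We call $B$ the \emph{bandwidth}. Computation is unrestricted, and both private and public randomness are allowed. The model is also called the shared blackboard model with vertex-partitioned inputs, or adaptive distributed sketching~\cite{DKO14,AGM12,AKZ22}.

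A single round with polylogarithmic bandwidth is enough for connectivity~\cite{AGM12} and for $(\Delta+1)$-coloring~\cite{ACK19}. Finding a maximal independent set (MIS) is harder. The algorithms of Luby~\cite{Luby86} and of Alon, Babai, and Itai~\cite{ABI86} take $O(\log n)$ rounds. If only the \emph{average} message has to be short, then $O(\log\log n)$ rounds suffice~\cite{ACGMW15,GGKMR18,Konrad18}. Assadi, Kol, and Oshman~\cite{AKO20} proved that one round needs bandwidth $\Omega(n^{1/2-\varepsilon})$. Assadi, Kol, and Zhang~\cite{AKZ22} proved that $r$ rounds need bandwidth $\Omega(n^{1/20^{r+1}})$, so polylogarithmic bandwidth needs $\Omega(\log\log n)$ rounds.

Assadi, Kol, and Zhang asked for the true tradeoff between $r$ and $B$. In particular, they asked whether $O(\log\log n)$ rounds are possible when \emph{every} message is short. We show that they are not, and we find the tradeoff. Throughout the paper,
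\[
 N=\lceil n^{9/10}\rceil,\qquad q=1/N,\qquad b=rB+\lceil3\log_2n\rceil .
\]

\begin{thm}[Broadcast lower bound]
\label{thm:mis}
Let $n$ be sufficiently large, and let $r,B\ge1$ be integers with
\[
 r\ln(B+\ln n)\le10^{-5}\ln n .
\]
Then every randomized $r$-round protocol with bandwidth $B$ outputs an MIS of $G\sim G(n,q)$ with probability at most $e^{-\sqrt n}$. The same holds when $G$ is conditioned to be triangle-free.
\end{thm}

A batched version of the greedy algorithm matches this bound.

\begin{thm}[Matching protocol]
\label{thm:upper}
For $n\ge4$ and $B\ge100\log_2n$, there is a protocol with bandwidth $B$ that takes $O\bigl(1+\log n/\log(B/\log n)\bigr)$ rounds and outputs an MIS of any $n$-vertex graph with probability at least $1-1/n$.
\end{thm}

Hence, for every fixed $\varepsilon>0$ and all $\log^{1+\varepsilon}n\le B\le n$, the round complexity of MIS is $\Theta(\log n/\log B)$. Equivalently, for $r=o(\log n/\log\log n)$, the optimal bandwidth is $n^{\Theta(1/r)}$. For $r=1$, a separate short argument shows that the trivial protocol, in which everybody writes its whole neighborhood, is optimal.

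\begin{thm}[One round]
\label{thm:one}
For sufficiently large $n$, a one-round protocol that outputs an MIS with probability at least $2/3$ on every $n$-vertex graph has bandwidth at least $n/600$.
\end{thm}

\paragraph{The edge-sharing barrier.}
Every edge is seen by both of its endpoints. The players' inputs are therefore dependent, and contributions to different messages can cancel. This is what makes the connectivity sketch of~\cite{AGM12} work. It also means that the referee may learn about a pair of vertices from the whole blackboard, although no single message says anything about that pair. The argument of~\cite{AKZ22} copes with this by passing to a polynomially smaller instance each time it removes a round, so it stops after $O(\log\log n)$ rounds. Lower bounds for the LOCAL model do not apply either, because the blackboard carries information across any distance in one round.

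\paragraph{Overcoming the edge-sharing barrier.}
Our starting point is the $\Omega(\log n/\log\log n)$ LOCAL lower bound of Khoury and Schild~\cite{KS26}. We use neither their theorem nor their graph, but we take three ideas from their proof.
\begin{enumerate}[itemsep=1pt]
 \item Bound the size of \emph{any} independent set that an algorithm can find, and use maximality only at the end.
 \item Remove one round at a time, keeping only the part of the output that lies in a short list determined by the smaller view. Each step loses an amount logarithmic in the length of the list, and the lists do not grow.
 \item Obtain short lists from the following fact. If two conditionally independent parties choose nonadjacent sets in a random bipartite graph, then one of the two choices was predictable.
\end{enumerate}
In~\cite{KS26}, the two parties are the endpoints of an edge in a high-girth skeleton. Our parties are the two sides of a random cut of $V$. They are conditionally independent once the blackboard and the edges across the cut are fixed. Section~\ref{sec:overview} explains what else has to change.

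\paragraph{The size theorem.}
Our main technical result plays the role of the occupancy theorem in~\cite{KS26}.

\begin{thm}[Size bound]
\label{thm:size}
There is an absolute constant $n_0$ such that the following holds for all $n\ge n_0$ and all integers $r,B\ge1$. Run any randomized $r$-round protocol with bandwidth $B$ on $G\sim G(n,q)$, and let $I\subseteq V$ be its output. With probability at least $1-\exp(-n^{3/5})$, either $I$ is not independent or
\begin{equation}
 \boxed{\quad |I|\le2000\,rN\ln b.\quad}
 \label{eq:size}
\end{equation}
\end{thm}

Every MIS of $G(n,q)$ has $\Omega(N\ln n)$ vertices with high probability, so Theorem~\ref{thm:mis} follows. A proper coloring with few colors has a large color class, so we also obtain the following.

\begin{cor}[Coloring triangle-free graphs]
\label{cor:color}
Let $n$ be sufficiently large and let $\Delta=\lfloor2n^{1/10}\rfloor$. Suppose that an $r$-round protocol with bandwidth $B$ outputs a proper $k$-coloring with probability greater than $e^{-\sqrt n}$ on every $n$-vertex triangle-free graph of maximum degree at most $\Delta$. Then $k\ge\Delta/(5000\,r\ln b)$.
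\end{cor}

For fixed $\gamma\in(0,1)$, the palette sparsification theorem of Alon and Assadi~\cite{AA20} colors triangle-free graphs with $O(\Delta/(\gamma\log\Delta))$ colors in one round with bandwidth $\widetilde O(\Delta^{2\gamma})$. Corollary~\ref{cor:color} shows that no protocol with this bandwidth and a constant number of rounds can save more than a constant factor.

\subsection{Related Work}

The closest earlier results are those of~\cite{AKO20,AKZ22}, which also cover matchings. When each edge is seen by only one endpoint, Alon, Nisan, Raz, and Weinstein~\cite{ANRW15} proved an $\Omega(\log\log n)$ round lower bound for approximate bipartite matching. Braverman and Oshman~\cite{BO17} raised it to $\Omega(\log n/\log\log n)$. Assadi, Kol, and Zhang remark that the latter technique appears tied to unshared edges. Chen and Grossman~\cite{CG19} proved broadcast lower bounds for planted clique on random \emph{directed} graphs, where the inputs are independent. See Robinson and Tan~\cite{RT26} for recent one-round lower bounds.

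Assadi, Konrad, Naidu, and Sundaresan~\cite{AKNS24} showed that semi-streaming MIS takes $\Theta(\log\log n)$ passes. That model limits total memory, and it has no limit per vertex. Theorem~\ref{thm:mis} shows that a limit per vertex is exponentially more costly. It also gives an exponential gap between the broadcast and unicast congested cliques, since MIS takes $O(\log\log n)$ rounds in the latter~\cite{GGKMR18,Konrad18}.

Several of our tools are borrowed. Section~\ref{sec:elimination} combines the density-restoring partition of G\"o\"os, Pitassi, and Watson~\cite{GPW17} with pruning in the style of the thickness lemma of Raz and McKenzie~\cite{RM99}. It ends with the classical greedy argument for dominating a tournament. Section~\ref{sec:level} uses the blowing-up lemma~\cite{AGK76}. The instance for Theorem~\ref{thm:one} is a variant of the streaming instances in~\cite{ACK19,CDK19}. The protocol for Theorem~\ref{thm:upper} follows the known method of running the greedy algorithm on a sample~\cite{ACGMW15,GGKMR18,Konrad18}, with nonuniform sampling as in~\cite{Luby86,CEFH25}. We include it to cover bandwidths close to $\log n$.

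\subsection{Open Problems}

\paragraph{Problem 1:} \emph{How many rounds does MIS take with bandwidth $O(\log n)$?}

Our bounds do not match when $B\le\log^{1+o(1)}n$. For $B=O(\log n)$, the answer lies between $\Omega(\log n/\log\log n)$ and $O(\log n)$.

\paragraph{Problem 2:} \emph{What is the exact exponent of $n$ in the optimal bandwidth for a fixed $r\ge2$?}

We determine this exponent only up to an absolute constant factor.

\paragraph{Problem 3:} \emph{What is the tradeoff for maximal matching?}

Our argument says nothing about matchings, because a large matching is easy to find in a random graph.

\section{Technical Overview}
\label{sec:overview}

This section is informal. We describe the hard instance and then the proof of Theorem~\ref{thm:size}.

\subsection{The Hard Instance}

In $G(n,q)$, the natural unit for the size of a vertex set is $N=1/q$. A typical set of $sN$ vertices leaves an $e^{-s}$ fraction of the graph undominated. An MIS must therefore reach $s=\Omega(\log n)$.

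A natural protocol repeatedly chooses a pool of $\beta N$ undominated vertices. Each of them has about $\beta$ neighbors in the pool and writes down their names. The referee then finds $\Theta(N\log\beta)$ independent vertices in the pool. So $s$ grows \emph{additively}, by about $\log B$ in each step. We show that no protocol is faster.

\subsection{The Shortlist Argument}

Suppose that a list of $mN$ vertices is chosen without looking at the edges inside it. By a union bound, it contains no independent set larger than $O(N\log m)$. We work backwards from the final output to such a list, with $m=b^{O(1)}$. Each round costs us $O(N\log b)$ vertices of the output.

A single list is not enough. A protocol can work on many disjoint vertex sets at once and pick one of them in its last round. We therefore use \emph{catalogs}, which are families of lists. A catalog with up to $2^N$ lists does not affect the union bound. This slack is our reason for choosing a sparse graph, in which $N$ is polynomially large.

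Fix a cut $(U,\Ub)$ of $V$. A \emph{public} catalog at time $t$ may depend on the first $t$ rounds and on the edges across the cut. A \emph{private} catalog for the side $U$ may depend on the edges inside $U$ as well. One round is removed in three steps.

\paragraph{1. From public at time $t$ to private at time $t-1$ (Proposition~\ref{prop:eliminate}):}
Only the players of a set $W$ see the edges inside $W$, and they write at most $rB|W|$ bits. It follows that the pairs whose nonadjacency is known at time $t$ form a graph $K$ of degeneracy $O(bN)$. A large independent set inside a public list must have at least half of its pairs in $K$. It is then almost covered by $O(\log n)$ out-neighborhoods in a low-outdegree orientation of $K$. The side $U$ can compute $K$ at time $t-1$, because it knows what its own players are about to write. The new catalog does not depend on the old one, so nothing grows from round to round.

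\paragraph{2. Keeping the sides level (Proposition~\ref{prop:level}):}
The next step needs private catalogs on both sides of the cut, but it helps only one side. Used alone, it would halve the fraction of useful cuts in every round. To prevent this, we use the fact that the protocol does not know the cut. If a constant fraction of all sets $U$ are useful, then almost every set is within Hamming distance $O(\sqrt n)$ of a useful one. The missing edges are few enough that a catalog can try every possibility for them.

\paragraph{3. From private to public (Proposition~\ref{prop:public}):}
Given the public information, the two sides are independent. Draw many samples of each side, and let the public catalog consist of small unions of the sampled lists. Suppose that both true sides often hold nonadjacent sets that this catalog misses. Then the K\H{o}v\'ari--S\'os--Tur\'an theorem gives a large grid of disjoint lists with an empty biclique in every position. A random graph has no such grid.

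\subsection{Outline and Reading Advice}

Section~\ref{sec:reduction} derives Theorem~\ref{thm:mis} and Corollary~\ref{cor:color} from Theorem~\ref{thm:size}. Section~\ref{sec:prelim} defines views and catalogs. Section~\ref{sec:warmup} proves Theorem~\ref{thm:one} and is not used later. Sections~\ref{sec:elimination}--\ref{sec:public} carry out the three steps above and can be read in any order. Section~\ref{sec:final} combines them, and Appendix~\ref{app:upper} proves Theorem~\ref{thm:upper}. To see the structure first, read the definitions in Section~\ref{sec:prelim}, the statements of the three propositions, and then Section~\ref{sec:final}.

\section{From the Size Bound to MIS and Coloring}
\label{sec:reduction}

Except in Appendix~\ref{app:upper}, we assume from now on that $n$ exceeds a sufficiently large absolute constant.

\begin{lem}[Dominating sets are large]
\label{lem:dominating}
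With probability at least $1-e^{-N}$, every dominating set of $G\sim G(n,q)$ has more than $(N\ln n)/20$ vertices.
\end{lem}
\begin{proof}
Let $s=\lfloor(N\ln n)/20\rfloor$. Supersets of dominating sets are dominating, so it suffices to exclude sets of size exactly $s$. Fix such a set. Each other vertex is undominated with probability
\[
 (1-q)^s\ge e^{-qs/(1-q)}\ge n^{-1/19},
\]
and these events are independent. Since $n-s\ge n/2$, the set dominates with probability at most $\exp(-n^{18/19}/2)$. There are at most $n^s=\exp(O(n^{9/10}\ln^2n))$ sets, and a union bound finishes the proof.
\end{proof}

\begin{lem}[Conditioning is cheap]
\label{lem:triangle}
With probability at least $\exp(-n^{3/10})$, the graph $G\sim G(n,q)$ is triangle-free and has maximum degree at most $2n^{1/10}$.
\end{lem}
\begin{proof}
Harris's inequality~\cite{Harris60} says that decreasing events in a product space are positively correlated. The absence of any given triangle is a decreasing event, and so is the degree bound. The degree bound has probability $1-o(1)$ by a Chernoff bound. The probability in question is thus at least $(1-o(1))(1-q^3)^{\binom n3}\ge\exp(-n^{3/10})$.
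\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:mis}]
The hypothesis gives $r\le\ln n$, so $b\le(B+5)\ln n\le(B+\ln n)^2$. Hence
\[
 2000\,rN\ln b\le4000\,rN\ln(B+\ln n)\le(N\ln n)/20 .
\]
An MIS is both independent and dominating. By Theorem~\ref{thm:size} and Lemma~\ref{lem:dominating}, the protocol succeeds with probability at most $\exp(-n^{3/5})+e^{-N}$. By Lemma~\ref{lem:triangle}, conditioning on triangle-freeness multiplies this bound by at most $\exp(n^{3/10})$. In both cases the result is below $e^{-\sqrt n}$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:color}]
Let the referee output a largest color class. If $k<\Delta/(5000\,r\ln b)$, this class has at least $n/k>2000\,rN\ln b$ vertices. By Lemma~\ref{lem:triangle}, on $G(n,q)$ the output is an independent set of this size with probability at least $\exp(-\sqrt n-n^{3/10})$. This contradicts Theorem~\ref{thm:size}.
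\end{proof}

\section{Preliminaries}
\label{sec:prelim}

The random strings are independent of the input. It therefore suffices to prove Theorem~\ref{thm:size} for each fixed value of these strings. Except in Section~\ref{sec:warmup}, we fix a deterministic $r$-round protocol with bandwidth $B$, and $G\sim G(n,q)$.

\subsection{Views and Catalogs}

We identify a graph with its edge set. A set of pairs is \emph{empty} in a graph if it contains no edge of that graph. For $U\subseteq V$, let $\Ub=V\setminus U$, let $G[U,\Ub]$ be the set of edges across the cut, and let $\mu_U$ be the distribution of $G[U]$.

Let $\Pi_t$ be the content of the blackboard after $t$ rounds. The \emph{cut view} and the \emph{side view} at time $t$ are
\[
 C_t(U)=\bigl(\Pi_t,\,G[U,\Ub]\bigr),\qquad
 S_t(U)=\bigl(\Pi_t,\,G[U,\Ub],\,G[U]\bigr).
\]
Note that $C_t(U)=C_t(\Ub)$. The set $U$ belongs to the analysis, and the protocol does not depend on it.

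Let $X_t(U)$ be the set of graphs $x$ on $U$ with the following property. For every $j\le t$, each player of $U$ would write its recorded round-$j$ message if the blackboard were $\Pi_{j-1}$ and its edges were given by $x\cup G[U,\Ub]$.

\begin{lem}[Product structure across a cut]
\label{lem:product}
Fix $U$ and $0\le t\le r$.
\begin{enumerate}[label=(\alph*),itemsep=1pt]
 \item Conditional on $C_t(U)$, the graphs $G[U]$ and $G[\Ub]$ are independent, and $G[U]$ has distribution $\mu_U(\,\cdot\mid X_t(U))$.
 \item The set $X_t(U)$ is determined by $C_t(U)$. If $t\ge1$, it is also determined by $S_{t-1}(U)$.
\end{enumerate}
\end{lem}
\begin{proof}
Fix the cut edges and a value $\pi$ of the blackboard. Let $X$ and $Y$ be the corresponding values of $X_t(U)$ and $X_t(\Ub)$. By induction on the rounds, $\Pi_t=\pi$ holds exactly when $G[U]\in X$ and $G[\Ub]\in Y$. The graphs $G[U]$, $G[\Ub]$, and $G[U,\Ub]$ are independent before conditioning, which gives (a).

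The definition of $X_t(U)$ involves only the cut edges, $\Pi_{t-1}$, and the round-$t$ messages of the players in $U$. These messages appear in $\Pi_t$, and they can also be computed from $S_{t-1}(U)$. This gives (b).
\end{proof}

A \emph{list} is a subset of $V$. We use two kinds of catalogs.
\begin{itemize}[itemsep=1pt]
 \item A \emph{public catalog} for $(U,t)$ assigns to each value of $C_t(U)$ a nonempty family of at most $2^N$ lists, each of size at most $b^7N$.
 \item A \emph{private catalog} for $(U,t)$ of \emph{width} $M$ assigns to each value of $S_t(U)$ a nonempty family of at most $M$ lists, each of size at most $b^3N$.
\end{itemize}
We use the same symbol for a catalog and for the family that it assigns to the actual view. A family \emph{covers $T$ up to $\lambda$} if one of its lists $\Lambda$ satisfies $|T\setminus\Lambda|\le\lambda$.

\subsection{Standard Tools}

\begin{description}[itemsep=1pt]
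 \item[Chernoff bound {\cite[Theorem 4.4]{MU05}}.] If $X$ is a sum of independent indicators and $a\ge6\E X$, then $\Prob[X\ge a]\le2^{-a}$.
 \item[Bounded differences {\cite{McDiarmid89}}.] Let $f$ be a function of $n$ independent bits that changes by at most $1$ when one bit is flipped. For $a\ge0$, each of the events $f\ge\E f+a$ and $f\le\E f-a$ has probability at most $e^{-2a^2/n}$.
 \item[K\H{o}v\'ari--S\'os--Tur\'an {\cite{KST54}}.] A bipartite graph with $Z$ vertices on each side and no $K_{\ell,\ell}$ has at most $(\ell-1)^{1/\ell}Z^{2-1/\ell}+(\ell-1)Z\le3\ell Z^{2-1/\ell}$ edges.
\end{description}

\subsection{Table of Parameters}

Sections~\ref{sec:elimination}--\ref{sec:public} assume that $b\le n^{1/40}$. The other case of Theorem~\ref{thm:size} is easy and is handled in Section~\ref{sec:final}. We have not optimized any constant.

\begin{center}
\renewcommand{\arraystretch}{1.2}
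\begin{tabular}{lll}
\hline
Parameter & Value & Role\\
\hline
$N=1/q$ & $\lceil n^{9/10}\rceil$ & unit of size for vertex sets\\
$b$ & $rB+\lceil3\log_2n\rceil$ & bits per player, plus room for a union bound\\
$\kappa$ & $\lceil100N\ln b\rceil$ & vertices lost in one step\\
$w$ & $\lfloor3\sqrt n\rfloor$ & distance to a useful cut\\
$Q$ & $2^{\lceil n^{2/3}\rceil}$ & width of an enlarged private catalog\\
$\ell$ & $b^4$ & side length of a grid\\
\hline
\end{tabular}
\end{center}

We will use $w\le\kappa$, $2\ln(n+1)\le b$, and $(3/4)^bn<1$. Since $\kappa\ge eN$, a list of size at most $b^jN$ has at most
\begin{equation}
 (eb^jN/\kappa)^\kappa\le b^{j\kappa}
 \label{eq:subsets}
\end{equation}
subsets of size $\kappa$.

\section{Warmup: One Round Needs Linear Bandwidth}
\label{sec:warmup}

This section illustrates a principle that returns in Section~\ref{sec:elimination}: all information about the edges inside a set must come from the players of that set. The streaming lower bounds of~\cite{ACK19,CDK19} join two copies of one graph by a biclique and hide one pair of vertices. We make the two graphs and their hidden pairs independent. Then no player sees both a graph and the position of its hidden pair.

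\begin{proof}[Proof of Theorem~\ref{thm:one}]
Let $m=\lfloor n/2\rfloor$ and take disjoint sets $V_1,V_2$ of size $m$. If $n$ is odd, the remaining vertex is isolated. For $i=1,2$, choose $H_i\sim G(m,1/2)$ on $V_i$ and a uniform pair $e_i\subseteq V_i$, with all four choices independent. The input consists of $H_1$, $H_2$, and all edges between $V_1\setminus e_1$ and $V_2\setminus e_2$. Let $\xi_i$ indicate whether $e_i$ is an edge of $H_i$. By averaging, we may assume that the protocol is deterministic and succeeds with probability at least $2/3$ on this distribution.

Any MIS $I$ avoids $V_i\setminus e_i$ for some $i$. The two vertices of $e_i$ have no neighbors outside $V_i$. Hence $e_i\subseteq I$ if and only if $\xi_i=0$. Given the blackboard and $e_1,e_2$, we can therefore choose an index $i$ and guess $\xi_i$ correctly with probability at least $2/3$.

The input of a player $v\in V_1$ is determined by its edges in $H_1$, the pair $e_2$, and one bit saying whether $v\in e_1$. Let $M_1$ record, for every $v\in V_1$, the message that $v$ writes for \emph{each} value of this bit. Then $M_1$ has $2mB$ bits and is a function of $(H_1,e_2)$. Define $M_2$ symmetrically. The tuple $D=(M_1,M_2,e_1,e_2)$ determines the blackboard.

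For fixed $e_2$, the $\binom m2$ bits of $H_1$ are independent. Their mutual informations with $M_1$ thus sum to at most $2mB$ bits. The pair $e_1$ is uniform and independent of $(H_1,e_2)$. Also, $M_2$ is independent of $H_1$ given $(e_1,e_2)$. Hence $D$ has at most $2mB/\binom m2=4B/(m-1)$ bits of mutual information with the uniform bit $\xi_1$. The same holds for $\xi_2$. Pinsker's inequality gives
\[
 \E\bigl|\Prob[\xi_i=1\mid D]-\tfrac12\bigr|\le\sqrt{2B/(m-1)}\qquad(i=1,2).
\]
Any rule that uses $D$ to choose $i$ and guess $\xi_i$ is thus correct with probability at most $\frac12+2\sqrt{2B/(m-1)}$. It follows that $B\ge(m-1)/288\ge n/600$.
\end{proof}

\section{Round Elimination by Density Restoration}
\label{sec:elimination}

Fix $U\subseteq V$ and write $\mu=\mu_U$. We first isolate the pairs inside $U$ whose nonadjacency the blackboard may have revealed. We then turn these pairs into short lists.

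\subsection{Splitting a Set of Graphs into Cells}

Let $W\subseteq U$ with $|W|\ge N$. A \emph{$W$-fiber} is a set of graphs on $U$ obtained by fixing the status of every pair that is not contained in $W$. A set $R$ of graphs on $U$ is \emph{thick} if, for every such $W$ and every $W$-fiber $\Phi$ that meets $R$,
\[
 \mu(R\mid\Phi)\ge2^{-b|W|}.
\]

Given a set $X$ of graphs on $U$, start with $R=X$ and repeat the following until no graph remains in $R$. All choices are made by a fixed rule, so the outcome depends only on $X$.
\begin{enumerate}[itemsep=1pt]
 \item If $R$ is not thick, choose a pair $(W,\Phi)$ that witnesses this, and \emph{discard} $R\cap\Phi$ from $R$.
 \item If $R$ is thick, choose $K\subseteq\binom U2$ to maximize
 \[
  \psi(K)=e^{q|K|/2}\,\mu(K\text{ is empty}\mid R).
 \]
 Remove the set $\{x\in R:K\text{ is empty in }x\}$ from $R$, and call it a \emph{cell} with \emph{label} $K$.
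\end{enumerate}
Since $\psi(K)\ge\psi(\varnothing)=1$, every cell is nonempty. Each step removes at least one graph, so the procedure ends.

\begin{lem}[Cells are random outside a sparse label]
\label{lem:cells}
Let $\Gamma$ be a cell with label $K$.
\begin{enumerate}[label=(\alph*),itemsep=1pt]
 \item Every $F\subseteq\binom U2\setminus K$ satisfies $\mu(F\text{ is empty}\mid\Gamma)\le e^{-q|F|/2}$.
 \item The graph $K$ has an orientation with all outdegrees at most $3bN$.
\end{enumerate}
\end{lem}
\begin{proof}
Let $R$ be the thick set from which $\Gamma$ was removed. The probability in (a) equals $e^{-q|F|/2}\psi(K\cup F)/\psi(K)$, and $K$ maximizes $\psi$.

For (b), take $W\subseteq U$ with $|W|\ge N$. Put $K_1=K\cap\binom W2$ and $K_0=K\setminus K_1$. The inequality $\psi(K)\ge\psi(K_0)$ gives
\begin{equation}
 \mu(K_1\text{ is empty}\mid R,\ K_0\text{ is empty})\ge e^{-q|K_1|/2}.
 \label{eq:label-lower}
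\end{equation}
The event that $K_0$ is empty is a union of $W$-fibers. For each such fiber $\Phi$ that meets $R$, thickness gives
\[
 \mu(K_1\text{ is empty}\mid R\cap\Phi)
 \le\frac{(1-q)^{|K_1|}}{\mu(R\mid\Phi)}
 \le e^{-q|K_1|}\,2^{b|W|}.
\]
The left side of \eqref{eq:label-lower} is an average of these probabilities. Therefore $|K_1|\le(2\ln2)\,bN|W|$, and $K[W]$ has a vertex of degree at most $3bN$. The same conclusion is trivial for nonempty $W$ with $|W|<N$. Now repeatedly delete a vertex of minimum degree, and orient its remaining edges away from it.
\end{proof}

The next lemma is the only place where we use the bound on the length of each individual message.

\begin{lem}[The true graph is rarely discarded]
\label{lem:discard}
Fix $t\le r$ and run the procedure on $X_t(U)$. Then $G[U]$ is discarded with probability at most $e^{-N}$.
\end{lem}
\begin{proof}
Fix $W\subseteq U$ with $|W|=j\ge N$, and condition on the status of all pairs of $V$ that are not contained in $W$. This fixes the cut edges and the $W$-fiber $\Phi$ that contains $G[U]$. It also fixes the input of every player outside $W$. So $\Pi_t$ is determined by the messages of the players in $W$, and it takes at most $2^{rBj}$ values as $G[W]$ varies.

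Each of these values determines $X_t(U)$ and hence one run of the procedure. That run uses the pair $(W,\Phi)$ at most once, since $R\cap\Phi$ has no elements afterwards. The graphs discarded in that step have probability less than $2^{-bj}$ given $\Phi$. Thus $G[U]$ is discarded in a step that uses $W$ with probability at most $2^{(rB-b)j}\le n^{-3j}$. Summing over $W$ gives $\sum_{j\ge N}n^{-2j}\le e^{-N}$.
\end{proof}

\subsection{From Labels to Shortlists}

\begin{lem}[Listed independent sets must use the label]
\label{lem:listed}
Fix $K\subseteq\binom U2$ and a family of at most $2^N$ lists, each of size at most $b^7N$. Let $x$ be a random graph on $U$ in which every $F\subseteq\binom U2\setminus K$ is empty with probability at most $e^{-q|F|/2}$. Then the following holds with probability at least $1-e^{-N}$. Every independent set of $x$ that has at least $\kappa$ vertices and lies inside a list has at least half of its pairs in $K$.
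\end{lem}
\begin{proof}
By averaging over subsets, it suffices to consider sets of size exactly $\kappa$. By \eqref{eq:subsets}, the lists contain at most $2^Nb^{7\kappa}$ such sets. A set with more than half of its pairs outside $K$ is independent with probability at most $e^{-q\kappa(\kappa-1)/8}\le b^{-12\kappa}$. The union bound gives $2^Nb^{-5\kappa}\le e^{-N}$.
\end{proof}

\begin{lem}[Time zero]
\label{lem:zero}
Let $\mc F$ be a public catalog for $(U,0)$. With probability at least $1-e^{-N}$, every independent set $T\subseteq U$ that lies inside a list of $\mc F$ has fewer than $\kappa$ vertices.
\end{lem}
\begin{proof}
The family $\mc F$ depends only on the cut edges, which are independent of $G[U]$. Condition on them and apply Lemma~\ref{lem:listed} with $K=\varnothing$.
\end{proof}

\begin{prop}[Removing one round]
\label{prop:eliminate}
Let $1\le t\le r$, and let $\mc F$ be a public catalog for $(U,t)$. There is a private catalog $\mc A$ for $(U,t-1)$ of width $(n+1)^b$ such that the following holds with probability at least $1-2e^{-N}$. Every independent set $T\subseteq U$ that lies inside a list of $\mc F$ is covered by $\mc A$ up to $\kappa$.
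\end{prop}
\begin{proof}
The view $S_{t-1}(U)$ contains $G[U]$, and it determines $X_t(U)$ by Lemma~\ref{lem:product}(b). So it determines whether $G[U]$ is discarded. If not, it also determines the cell $\Gamma$ that contains $G[U]$ and the label $K$ of that cell.

If $G[U]$ is discarded, let $\mc A=\{\varnothing\}$. Otherwise fix an orientation of $K$ as in Lemma~\ref{lem:cells}(b), and let $L(v)$ consist of $v$ and its out-neighbors. Let $\mc A$ be the family of all unions of at most $b$ of the sets $L(v)$. It has at most $(n+1)^b$ lists, each of size at most $b(3bN+1)\le b^3N$.

Condition on $C_t(U)$ and on the cell $\Gamma$ that contains $G[U]$. This fixes $\mc F$ and $K$. By Lemma~\ref{lem:product}(a), the graph $G[U]$ now has distribution $\mu(\,\cdot\mid\Gamma)$. By Lemma~\ref{lem:cells}(a), we may apply Lemma~\ref{lem:listed}. Together with Lemma~\ref{lem:discard}, this shows that with probability at least $1-2e^{-N}$, the graph $G[U]$ is not discarded and the conclusion of Lemma~\ref{lem:listed} holds.

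Assume this event, and let $T$ be as in the statement. Any $T'\subseteq T$ with $|T'|\ge\kappa$ has at least half of its pairs in $K$. So some $v\in T'$ has at least $(|T'|-1)/4$ out-neighbors in $T'$, and $L(v)$ contains at least a quarter of $T'$. Starting from $T$, remove such sets $L(v)$ until fewer than $\kappa$ vertices remain. This takes at most $b$ steps, because $(3/4)^bn<1$. The union of the removed sets belongs to $\mc A$.
\end{proof}

\section{Keeping the Two Sides Level}
\label{sec:level}

Call a graph \emph{light} if every set of at most $w$ vertices is incident with at most $n^{5/8}$ edges.

\begin{lem}[Random graphs are light]
\label{lem:light}
The graph $G$ is light with probability at least $1-\exp(-n^{0.61})$.
\end{lem}
\begin{proof}
A fixed set of at most $w$ vertices is incident with at most $wnq\le3n^{3/5}$ edges in expectation. By the Chernoff bound and a union bound, the failure probability is at most $(n+1)^w2^{-n^{5/8}}\le\exp(-n^{0.61})$.
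\end{proof}

In the next statement the graph is fixed. Fractions refer to the $2^n$ subsets $U$ of $V$.

\begin{prop}[From many cuts to almost all cuts]
\label{prop:level}
Fix $t$. For every $U\subseteq V$, let $\mc A^U$ be a private catalog for $(U,t)$ of width $(n+1)^b$. There are private catalogs $\widehat{\mc A}^U$ for $(U,t)$ of width $Q$ such that the following holds for every light input graph, every $I\subseteq V$, and every $\lambda\ge0$.

If $\mc A^U$ covers $I\cap U$ up to $\lambda$ for at least a $1/5$ fraction of the sets $U$, then $\widehat{\mc A}^U$ covers $I\cap U$ up to $\lambda+w$ for at least a $99/100$ fraction of the sets $U$.
\end{prop}
\begin{proof}
A \emph{guess} for $U$ consists of a set $U^*$ with $|U^*\triangle U|\le w$ and a set of at most $n^{5/8}$ pairs. The pairs are meant to be the edges incident with $U^*\setminus U$. The view $S_t(U)$ already contains $\Pi_t$ and all edges incident with $U$. So the view and a guess together give a candidate value for $S_t(U^*)$.

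Let $\widehat{\mc A}^U$ be the union of the families that the catalogs $\mc A^{U^*}$ assign to these candidates. Candidates that are not possible views are skipped. The number of lists is at most
\[
 (n+1)^w\cdot n^{2n^{5/8}}\cdot(n+1)^b\le Q .
\]
If the input is light, then for each $U^*$ within distance $w$ of $U$ some guess is correct. In that case $\widehat{\mc A}^U$ contains the actual family $\mc A^{U^*}$.

Now fix a light input, $I$, and $\lambda$. Call $U^*$ \emph{useful} if $\mc A^{U^*}$ covers $I\cap U^*$ up to $\lambda$. Let $f(U)$ be the Hamming distance from $U$ to the nearest useful set. For uniform $U$, the bounded differences inequality gives
\[
 1/5\le\Prob[f=0]\le\exp\bigl(-2(\E f)^2/n\bigr),
\]
so $\E f\le\sqrt n$. Applying it again gives $\Prob[f>3\sqrt n]\le e^{-8}<1/100$.

If $f(U)\le3\sqrt n$, there is a useful $U^*$ within distance $w$ of $U$. A list that misses at most $\lambda$ vertices of $I\cap U^*$ misses at most $\lambda+w$ vertices of $I\cap U$. The family $\widehat{\mc A}^U$ contains such a list.
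\end{proof}

\section{From Private to Public Shortlists}
\label{sec:public}

Fix $U\subseteq V$. This section is our counterpart of the lemmas on almost-empty submatrices and diffuse distributions in~\cite{KS26}. Lists take the place of single vertices, and empty bicliques take the place of single nonedges.

\subsection{Random Cuts Contain No Grid}

A \emph{grid} consists of pairwise disjoint sets $A_1,\dots,A_\ell\subseteq U$ and $A'_1,\dots,A'_\ell\subseteq\Ub$, each of size at most $b^3N$, with the following property. For all $i,j\in[\ell]$, there are sets $T_{ij}\subseteq A_i$ and $T'_{ij}\subseteq A'_j$ of size $\kappa$ with no edge between them. Whether a grid exists depends only on $G[U,\Ub]$.

\begin{lem}[No grids]
\label{lem:grid}
The cut contains a grid with probability at most $e^{-N}$.
\end{lem}
\begin{proof}
There are at most $(n+1)^{2\ell b^3N}\le e^{\ell^2N}$ choices for the $2\ell$ sets. By \eqref{eq:subsets}, there are then at most $b^{6\kappa\ell^2}$ choices for all the sets $T_{ij}$ and $T'_{ij}$. The products $T_{ij}\times T'_{ij}$ are pairwise disjoint, so they are all empty with probability at most $e^{-q\kappa^2\ell^2}\le b^{-100\kappa\ell^2}$. The union bound gives $\exp(\ell^2(N-94\kappa\ln b))\le e^{-N}$.
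\end{proof}

\subsection{One of Two Independent Sides Is Predictable}

\begin{prop}[Publishing one side]
\label{prop:public}
Let $\mc A$ and $\mc A'$ be private catalogs of width $Q$ for $(U,t)$ and $(\Ub,t)$, respectively. There is a public catalog $\mc F$ for $(U,t)$ such that the following holds with probability at least $1-\exp(-n^{0.65})$.

Suppose that $T\subseteq U$ lies inside a list of $\mc A$, that $T'\subseteq\Ub$ lies inside a list of $\mc A'$, and that no edge joins $T$ to $T'$. Then $\mc F$ covers at least one of $T$ and $T'$ up to $\kappa$.
\end{prop}
\begin{proof}
We define $\mc F$ separately for each value of $C_t(U)$. If the cut contains a grid, set $\mc F=\{\varnothing\}$. By Lemma~\ref{lem:grid}, this case adds at most $e^{-N}$ to the failure probability.

Now fix a cut view with no grid. The family $\mc A$ becomes a function of $x=G[U]$, and $\mc A'$ becomes a function of $y=G[\Ub]$. Number their lists as $A_1(x),\dots,A_Q(x)$ and $A'_1(y),\dots,A'_Q(y)$, repeating lists if necessary.

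Put $Z=Q^{3\ell}$. Draw $x_1,\dots,x_Z$ from the conditional distribution of $G[U]$ and $y_1,\dots,y_Z$ from that of $G[\Ub]$, all independently. By Lemma~\ref{lem:product}(a), the pair $(x_1,y_1)$ has the true conditional distribution of the two sides. Let $\mc B_i$ be the family of all unions of at most $\ell$ lists of the form $A_z(x_h)$ with $h\ne i$. Define $\mc B'_j$ in the same way from the samples $y_h$ with $h\ne j$.

Call $(i,j)\in[Z]^2$ \emph{bad in color $(z,z')$} if there are sets
\[
 T\subseteq U\cap A_z(x_i),\qquad T'\subseteq\Ub\cap A'_{z'}(y_j)
\]
with no edge between them, such that $\mc B_i$ does not cover $T$ up to $\kappa$ and $\mc B'_j$ does not cover $T'$ up to $\kappa$.

We claim that the pairs that are bad in a fixed color $(z,z')$ contain no $K_{\ell,\ell}$. Suppose that all pairs in $J\times J'$ are bad in this color, where $|J|=|J'|=\ell$. For $i\in J$ and $j\in J'$, set
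\[
 P_i=\bigl(U\cap A_z(x_i)\bigr)\setminus\bigcup_{h\in J\setminus\{i\}}A_z(x_h),
 \qquad
 P'_j=\bigl(\Ub\cap A'_{z'}(y_j)\bigr)\setminus\bigcup_{h\in J'\setminus\{j\}}A'_{z'}(y_h).
\]
These sets are pairwise disjoint and have size at most $b^3N$. The two subtracted unions belong to $\mc B_i$ and $\mc B'_j$. So the sets $T,T'$ that make $(i,j)$ bad satisfy $|T\cap P_i|>\kappa$ and $|T'\cap P'_j|>\kappa$. The sets $P_i$ and $P'_j$ therefore form a grid, which is a contradiction.

By the K\H{o}v\'ari--S\'os--Tur\'an theorem, the fraction of pairs that are bad in at least one color is always at most
\[
 Q^2\cdot3\ell Z^{-1/\ell}=3\ell/Q .
\]
The samples on each side are exchangeable, so all pairs are equally likely to be bad. Thus $(1,1)$ is bad with probability at most $3\ell/Q$. By averaging, we can fix $x_2,\dots,x_Z$ and $y_2,\dots,y_Z$ so that this bound holds over the choice of $(x_1,y_1)$ alone.

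Set $\mc F=\mc B_1\cup\mc B'_1$, which now depends only on the cut view. Its lists have size at most $\ell b^3N=b^7N$. Their number is at most $2(ZQ+1)^\ell\le Q^{5\ell^2}$, and
\[
 \log_2Q^{5\ell^2}=5b^8\lceil n^{2/3}\rceil\le5n^{1/5}\lceil n^{2/3}\rceil\le N .
\]
So $\mc F$ is a public catalog. The conclusion of the proposition can fail for $(x_1,y_1)$ only if $(1,1)$ is bad. The total failure probability is at most $e^{-N}+3\ell/Q\le\exp(-n^{0.65})$.
\end{proof}

\section{Proof of the Size Bound}
\label{sec:final}

\begin{proof}[Proof of Theorem~\ref{thm:size}]
Suppose first that $b>n^{1/40}$. Then the right side of \eqref{eq:size} is at least $50N\ln n$. For $s=\lceil50N\ln n\rceil$, the graph has an independent set of size $s$ with probability at most $n^se^{-qs(s-1)/2}\le e^{-N}$. This proves the theorem in this case.

Now let $b\le n^{1/40}$. We may assume that $|I|\le b^7N$ always holds, by letting the referee keep only the first $b^7N$ vertices of a larger output. Since $b^7N>2000\,rN\ln b$, an independent output that violates \eqref{eq:size} still violates it after this change.

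\medskip\noindent\emph{The catalogs.}
For every $U$, let $\mc F_r^U=\{I\}$. This is a public catalog for $(U,r)$, because $I$ is a function of $\Pi_r$. For $t=r,r-1,\dots,1$, proceed as follows.
\begin{enumerate}[itemsep=1pt]
 \item For each $U$, obtain $\mc A_{t-1}^U$ from $\mc F_t^U$ by Proposition~\ref{prop:eliminate}.
 \item Obtain the catalogs $\widehat{\mc A}_{t-1}^U$ from these by Proposition~\ref{prop:level}.
 \item For each unordered cut $\{U,\Ub\}$, obtain one public catalog $\mc F_{t-1}^U=\mc F_{t-1}^{\Ub}$ from $\widehat{\mc A}_{t-1}^U$ and $\widehat{\mc A}_{t-1}^{\Ub}$ by Proposition~\ref{prop:public}.
\end{enumerate}
All of these catalogs are fixed functions, chosen before $G$ is drawn.

Call $U$ \emph{faulty} for $G$ if the conclusion fails in one of the $r$ applications of Proposition~\ref{prop:eliminate} to $U$, in one of the $r$ applications of Proposition~\ref{prop:public} to $\{U,\Ub\}$, or in Lemma~\ref{lem:zero} for $\mc F_0^U$. Since $r\le b\le n$, each fixed $U$ is faulty with probability at most $\exp(-n^{0.64})$.

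By Markov's inequality and Lemma~\ref{lem:light}, with probability at least $1-\exp(-n^{3/5})$ the graph $G$ is light and at most a $1/100$ fraction of the sets $U$ are faulty. Fix such a graph, and suppose that $I$ is independent. From here on, only $U$ varies.

\medskip\noindent\emph{The induction.}
Put $\lambda_t=3(r-t)\kappa$. We show for $t=r,r-1,\dots,0$ that
\begin{equation}
 \mc F_t^U\text{ covers }I\cap U\text{ up to }\lambda_t
 \text{ for at least a $1/4$ fraction of the sets }U .
 \label{eq:invariant}
\end{equation}
This is clear for $t=r$. Assume that it holds for some $t\ge1$.

At least a $0.24$ fraction of the sets $U$ are not faulty and have a list $\Lambda\in\mc F_t^U$ that misses at most $\lambda_t$ vertices of $I\cap U$. For such a set $U$, apply Proposition~\ref{prop:eliminate} to the independent set $I\cap U\cap\Lambda$. It shows that $\mc A_{t-1}^U$ covers $I\cap U$ up to $\lambda_t+\kappa$.

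By Proposition~\ref{prop:level} and $w\le\kappa$, the catalog $\widehat{\mc A}_{t-1}^U$ covers $I\cap U$ up to $\lambda_t+2\kappa$ for at least a $0.99$ fraction of the sets $U$. Complementation is a bijection on subsets of $V$. So for at least a $0.97$ fraction of the sets $U$, this covering property holds for both $U$ and $\Ub$, and $U$ is not faulty.

For such a set $U$, let $\Lambda$ and $\Lambda'$ be the covering lists of the two sides. No edge joins $I\cap U\cap\Lambda$ to $I\cap\Ub\cap\Lambda'$, because $I$ is independent. By Proposition~\ref{prop:public}, the catalog $\mc F_{t-1}^U=\mc F_{t-1}^{\Ub}$ covers $I\cap U$ or $I\cap\Ub$ up to $\lambda_t+3\kappa=\lambda_{t-1}$. Thus the property in \eqref{eq:invariant} holds at time $t-1$ for at least a $0.97/2>1/4$ fraction of the sets $U$. This completes the induction.

\medskip\noindent\emph{The conclusion.}
Combine \eqref{eq:invariant} at $t=0$ with Lemma~\ref{lem:zero}. For at least a $0.24$ fraction of the sets $U$,
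\[
 |I\cap U|\le\lambda_0+\kappa\le4r\kappa .
\]
For uniform $U$, the number $|I\cap U|$ is binomial with mean $|I|/2$ and variance $|I|/4$. If $|I|>16r\kappa$, Chebyshev's inequality bounds the probability of the displayed event by $4/|I|<0.24$, which is a contradiction. Therefore
\[
 |I|\le16r\kappa\le2000\,rN\ln b . \qedhere
\]
\end{proof}

\appendix
\section{Details of the Matching Protocol}
\label{app:upper}

Put $\beta=\lfloor B/(7\lceil\log_2(n+1)\rceil)\rfloor$. The hypotheses of Theorem~\ref{thm:upper} give $\beta\ge9$. The protocol maintains an independent set that everybody can compute from the blackboard. A vertex is \emph{live} if it is neither in this set nor adjacent to it. An edge is live if both of its endpoints are.

\subsection{One Phase}

A phase takes three rounds.
\begin{enumerate}[itemsep=1pt]
 \item Every vertex announces whether it is live. Each live vertex $v$ then knows its number $d(v)$ of live neighbors.
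 \item Each live vertex $v$ marks itself independently with probability $p_v=\min\{1,\beta/d(v)\}$, where $p_v=1$ if $d(v)=0$. It announces $d(v)$ and its mark. The live vertices are ordered by decreasing $d(v)$, with ties broken by name.
 \item A live vertex is \emph{eligible} if it has at most $6\beta$ marked earlier neighbors. Each live vertex announces whether it is eligible. If it is, it also writes the names of these neighbors.
\end{enumerate}
All messages fit into $B$ bits. Now scan the live vertices in order. Call $v$ \emph{open} if it is eligible and no earlier neighbor has been added in this phase. Add $v$ to the independent set if it is open and marked. The blackboard contains everything needed for this scan, and the set remains independent.

\begin{lem}[Progress in one phase]
\label{lem:phase}
If there are $m$ live edges before a phase, then in expectation at most $3m/\beta$ remain after it.
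\end{lem}
\begin{proof}
Every earlier neighbor of $v$ is marked with probability at most $\beta/d(v)$. So $v$ has at most $\beta$ marked earlier neighbors in expectation. By the Chernoff bound, it is ineligible with probability at most $2^{-6\beta}\le1/\beta$. In expectation, at most $m/\beta$ edges have an ineligible later endpoint.

Fix a live vertex $u$, and expose the marks in order. Whether a vertex is open depends only on earlier marks. Whenever we reach an open later neighbor $v$ of $u$, it is marked with probability $p_v\ge p_u$. Let $Y_u$ count the open later neighbors of $u$ that are found unmarked before any open later neighbor is found marked. Then
\[
 \E Y_u\le\frac{1-p_u}{p_u}\le\frac{d(u)}{\beta}.
\]

Suppose that an edge $uv$ remains live, where $u$ is earlier and $v$ is eligible. Then $v$ is open and unmarked. Moreover, no open later neighbor of $u$ is marked, since it would have been added. So $v$ is counted by $Y_u$. The expected number of such edges is at most $\sum_ud(u)/\beta=2m/\beta$.
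\end{proof}

\subsection{The Number of Phases}

\begin{proof}[Proof of Theorem~\ref{thm:upper}]
Run $k=\lceil6\ln n/\ln\beta\rceil$ phases. Since $3/\beta\le\beta^{-1/2}$, Lemma~\ref{lem:phase} bounds the expected number of live edges at the end by $n^2\beta^{-k/2}\le1/n$. So with probability at least $1-1/n$, no live edge remains. In one more round the live vertices announce themselves, and the referee adds them all. When no live edge remains, the result is an MIS. The number of rounds is $3k+1=O(1+\log n/\log(B/\log n))$.
\end{proof}

\end{document}
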